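```latex
\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\eps{\varepsilon}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\cS{\mathcal{S}}
\def\cK{\mathcal{K}}
\def\cG{\mathcal{G}}
\def\cW{\mathcal{W}}
\def\cL{\mathcal{L}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Singularity of random sign matrices to all exponential orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M_n$ be an $n\times n$ matrix of independent uniform signs. We prove that the probability that $M_n$ is singular, although any $k$ of its rows and any $k$ of its columns are linearly independent, is at most $(Ck^{-c})^n$. It follows that the singularity probability has a complete asymptotic expansion, as conjectured by Arratia and DeSalvo, and that with high probability one must change $\Omega(n)$ entries of $M_n$ to make it singular. The proof passes the $2^{-n}$ barrier of row-by-row arguments by studying the entropy of Schur complements.
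\end{abstract}

\maketitle

\section{Introduction}

Let $M_n$ be a uniformly random element of $\{-1,1\}^{n\times n}$. The guiding belief about the singularity of $M_n$ is that it has a \emph{local} cause: a few rows, or a few columns, happen to be linearly dependent. The most likely such cause is a pair of rows or columns that agree up to sign, which suggests that
\begin{equation}\label{eq:conj}
\PP(\det M_n=0)=(2+o(1))n^22^{-n}.
\end{equation}
Koml\'os \cite{Kom} proved that this probability tends to zero, and Kahn, Koml\'os and Szemer\'edi \cite{KKS} proved that it is exponentially small. After improvements by Tao and Vu \cite{TV06,TV07} and by Bourgain, Vu and Wood \cite{BVW}, Tikhomirov \cite{Tik} obtained the rate $(1/2+o(1))^n$. Jain, Sah and Sawhney \cite{JSS} found the leading term for non-uniform discrete entries, and Hu, Song and Wu \cite{HSW} recently proved \eqref{eq:conj}. For symmetric matrices, Campos, Jenssen, Michelen and Sahasrabudhe proved the bound $\exp(-c\sqrt{n\log n})$ in \cite{CJMS1} and an exponential bound in \cite{CJMS2}. A recent preprint \cite{OAI} gives the sharp exponential rate.

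The belief itself says much more than \eqref{eq:conj}. It predicts that, once short dependencies are excluded, singularity is rarer than \emph{any} exponential. Here the usual methods meet a barrier. They end by exposing one row and asking whether it lies in a hyperplane determined by the others, and the probability of this is either $0$ or at least $2^{-n}$. We pass this barrier and confirm the prediction.

\begin{theorem}\label{thm:main}
There are constants $C,c>0$ such that, for all $1\le k\le n$,
\[
\PP\big(\det M_n=0,\text{ but any $k$ rows and any $k$ columns are linearly independent}\big)\le (Ck^{-c})^n .
\]
\end{theorem}

This has the right form. For even $s$ with $k<s\le n$, the sum of $s$ given columns vanishes with probability at least $(2\sqrt s)^{-n}$. We have not tried to optimize $c$.

Arratia and DeSalvo \cite{AD} proved lower bounds for $\PP(\det M_n=0)$ by inclusion--exclusion over short null vectors, and conjectured that such expansions give the true asymptotics. Theorem~\ref{thm:main} shows that they do, to every order.

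\begin{corollary}\label{cor:exp}
For every $\eps>0$ there are finitely many rationals $\mu\in(\eps,1/2]$ and polynomials $Q_\mu\in\Q[x]$ such that
\[
\PP(\det M_n=0)=\sum_\mu Q_\mu(n)\mu^n+O_\eps(\eps^n).
\]
The sum is obtained by a finite inclusion--exclusion over left and right null vectors of bounded support.
\end{corollary}

The \emph{resilience} of a sign matrix is the least number of entries whose signs must be changed to make it singular. It is at most $n/2$, and Vu conjectured that the resilience of $M_n$ is typically $(1/2+o(1))n$; see \cite{Vu,FLM}. Exponential bounds on the singularity probability give a lower bound of order $n/\log n$. We obtain the correct order, though not the conjectured constant.

\begin{corollary}\label{cor:res}
There is $c>0$ such that the resilience of $M_n$ is at least $cn$ with probability $1-o(1)$.
\end{corollary}

All of this follows quickly from the next theorem, whose proof takes up most of the paper.

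\begin{theorem}\label{thm:dense}
For large $n$, the probability that $M_n$ has rank $n-1$, and that its left and right null vectors both have more than $n/2$ non-zero entries, is at most $n^{-n/10^6}$.
\end{theorem}

\subsection{Discussion of proof}
Null vectors of moderate size can be handled by a union bound. We may therefore condition on a singular matrix whose primitive integer null vectors are enormous. Suppose that this conditioning costs only $T=o(n\log n)$ in entropy.

Consider the Schur complement $\cS$ of $M_n$ onto its last $n^{0.85}$ or so rows and columns. Enlarging $\cS$ by one column reveals a linear functional $\xi$, and a count of lattice points shows that $\xi$ carries at most about $\frac12n\log n$ units of entropy. The first step is to show that it really carries this much, even though a row of $M_n$ carries only $n\log2$.

To see this we slide the Schur complement along the diagonal. At each move, the functional $\xi$ of a coordinate vector is exchanged for the functional $Z$ of a whole row. The entropy of $\cS$ is bounded, so for most moves $Z$ has barely more entropy than $\xi$. But flipping one entry of the row turns $Z$ into $Z\pm2\xi$ and hardly changes its law. Thus $\xi$ has small doubling. Consequently a combination $\sum_i2^iZ_i$ of $O(\log n)$ rows also has barely more entropy than $\xi$. This combination behaves like a row with entries of size $n^3$, and its entropy is easy to compute.

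In the second step we resample a corner of the matrix, conditionally on staying singular. The new matrix imposes a determinantal equation on several of the functionals $\xi$, and lattice points rarely satisfy this equation. Since the resampled corner reveals at most $T$ about the $\xi$, this contradicts the first step.

We borrow several ideas. The entropy inequalities are in the style of Ruzsa \cite{Ruz} and Tao \cite{Tao}, and the logarithmic cost of dilation parallels Bukh's theorem \cite{Bukh}. Near-independence is obtained by a form of the pinning argument \cite{Mon}. The lattice counts are crude versions of those of Schmidt \cite{Sch} and Katznelson \cite{Kat}. The union bounds use the nets of Rudelson and Vershynin \cite{RV09} and the greedy inverse Littlewood--Offord lemma of \cite{CJMS1}.

\medskip
\noindent\textbf{Remark:} We do not treat symmetric matrices. Our proof uses the independence of the rows, and also the freedom to permute rows and columns separately.

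\section{Proof of Theorem~\ref{thm:dense}}\label{sec:dense}

Throughout, $n$ is large, logarithms are natural, $|\cdot|$ is the Euclidean norm, and
\begin{gather*}
L=\lceil n^{0.8}\rceil,\qquad K=\lceil n^{0.85}\rceil,\qquad R=\lceil n^{0.9}\rceil,\qquad j=\lfloor10^{-4}n^{0.01}\log n\rfloor,\\
E=\exp(n^{0.23}),\qquad U=\exp(n^{0.99}),\qquad B=n^{1.1}.
\end{gather*}
The \emph{window} is the set of the last $3R$ indices in $[n]$. We write $\rho(x)=\max_g\PP(\sum_i\eps_ix_i=g)$, where the $\eps_i$ are independent uniform signs.

The \emph{height} $\hgt(\cS)$ of a subspace $\cS\subseteq\Q^N$ is the covolume of $\cS\cap\Z^N$. It equals the height of $\cS^\perp$. We use three standard facts about a lattice of rank $k$, covolume $W$ and successive minima $\mu_1,\dots,\mu_k$.
\begin{itemize}
\item[(L1)] $\mu_1\cdots\mu_k\le k^kW$, by Minkowski's second theorem.
\item[(L2)] If $\mu_k\le r$, then any coset has at most $(4kr)^k/W$ points in a ball of radius $r$. (There is a fundamental domain of diameter at most $kr$.)
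\item[(L3)] At most $2^k\prod_i(1+2r/\mu_i)$ lattice points have norm at most $r$; see \cite{Henk}.
\end{itemize}

\subsection{Regular matrices}
For a real matrix $N$ put $\Psi(N)=\frac12\log\det(n^{-4}I+N^TN)$. For an $n\times n$ sign matrix $M$ put $\lambda(M)=\Psi(M)-n\log2$, so that $\lambda(M)=\lambda(M^T)\le n\log n$. Call $M$ \emph{regular} if it has rank $n-1$ and both $M$ and $M^T$ have the following properties.
\begin{itemize}
\item[(R1)] Let $N$ be obtained from $M$ by deleting some rows and columns in the window, and suppose that $N$ has at least $L$ more rows than columns. Then $|Nx|\ge|x|/E$ for all $x$. There is a positive integer $e\le E$ such that $ex$ is integral whenever $Nx$ is integral. The logarithm of the height of the column space of $N$ is within $n^{0.91}$ of $\lambda(M)$.
\item[(R2)] The primitive integer null vector $v$ of $M$ has $|v|>U$. At least $99\%$ of the $K$-element subsets $A$ of the window satisfy $\rho(v_A)\le\exp(-n^{0.2})$.
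\item[(R3)] Let $\Delta\in\{0,\pm2\}^{n\times j}$ vanish outside the rows of the window, and let $\spn\Delta$ be its column space. The vectors $x\in\Z^n$ with $|x|\le U/n^2$ and $Mx\in\spn\Delta$ span a space of dimension at most $\log^2n$.
\end{itemize}
The following lemma is proved by union bounds in Section~\ref{sec:reg}.

\begin{lemma}\label{lem:reg}
The probability in Theorem~\ref{thm:dense} is at most $2\,\PP(M_n\text{ is regular})+n^{-n/10^5}$.
\end{lemma}

Write $\PP(M_n\text{ is regular})=e^{-T}$. By Lemma~\ref{lem:reg}, it suffices to prove that
\begin{equation}\label{eq:goal}
T\ge jn^{0.99}/10 .
\end{equation}
We may assume that $T\le n\log n$. \emph{For the rest of this section, $M$ is a uniformly random regular matrix}, and $\bar\lambda=\E\lambda(M)$. The law of $M$ is invariant under transposition, under sign changes of rows and of columns, and under permutations of the rows or of the columns of the window. We refer to these facts as \emph{symmetry}.

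We write $H$ for Shannon entropy and $I$ for mutual information. For a vector $X$ of $k$ signs let $\df(X\mid Y)=k\log2-H(X\mid Y)$. This quantity is non-negative, obeys the chain rule, and increases with further conditioning. Also $\df(M)=T$. We use the following standard facts.
\begin{itemize}
\item[(E1)] If $V$ is a function of $X_1$ and also a function of $X_2$, then $H(V)\le H(X_1)-H(X_1\mid X_2)$.
\item[(E2)] (Fano) Suppose that $X$ and $X'$ lie in a set of size at most $e^B$ determined by $Y$, and that the laws of $(X,Y)$ and $(X',Y)$ are at total variation distance $\eps$. Then $|H(X\mid Y)-H(X'\mid Y)|\le\eps B+1$.
\item[(E3)] Suppose that, for each value of $Y$, an event would have probability at most $e^{-\mu}$ if $X$ were uniform. Then its actual probability is at most $(\df(X\mid Y)+1)/\mu$.
\end{itemize}

By symmetry, the quantity $\df(\text{row }i\mid\text{earlier rows})$ increases with $i$ in the window. Hence
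\begin{equation}\label{eq:rowdef}
\df(\text{row }i\mid\text{earlier rows})\le T/(n-i+1).
\end{equation}
Similarly, if $i\le a$ and $l\le b$ lie in the window, then
\begin{equation}\label{eq:entrydef}
\df\big(M_{il}\mid\text{the other entries of }M_{[a]\times[b]}\big)\le\frac T{(n-a+1)(n-b+1)} .
\end{equation}
Indeed, reveal the entries in lexicographic order. By symmetry, each position $(i',l')$ with $i'\ge a$ and $l'\ge b$ contributes at least the left-hand side of \eqref{eq:entrydef} to $\df(M)$.

\subsection{Schur complements}
A \emph{frame} is a tuple $f=(a,a',b,b')$ of integers in $[n-3R,n]$ with $a\le a'$ and $b\le b'$, such that both $b'-a$ and $a'-b$ lie in $[L,3K]$. Given a frame, we regard $M$ as acting on $\Q^{b'}$ through its first $b'$ columns, and define
\[
\cK=\{x\in\Q^{b'}:(Mx)_i=0\text{ for }i\le a\},\qquad
\pi(x)=\big((x_l)_{b<l\le b'},\,((Mx)_i)_{a<i\le a'}\big).
\]
Put $\cS=\cS(f)=\pi(\cK)$ and $\Phi(f)=H(\cS(f))$. When $a=b$ and $M_{[a]\times[a]}$ is invertible, $\cS$ is the graph of a Schur complement.

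By (R1), $\dim\cK=b'-a$ and $\pi$ is injective on $\cK$. So each $y\in\Q^{b'}$ defines a linear functional
\[
Z(y):\cS\to\Q,\qquad Z(y)(s)=y\cdot\pi^{-1}(s).
\]
Increasing $a'$ by one replaces $\cS$ by the graph of $Z(M_{a'+1})$, where $M_{a'+1}$ is the next row. Decreasing $b$ by one replaces $\cS$ by the graph of $Z(e_b)$. Therefore
\begin{align*}
\out(f)&:=\Phi(a,a'+1,b,b')-\Phi(f)=H(Z(M_{a'+1})\mid\cS),\\
\inn(f)&:=\Phi(a,a',b-1,b')-\Phi(f)=H(Z(e_b)\mid\cS).
\end{align*}

There is also a duality. Let $\cS'$ be the space attached to $M^T$ and the frame $(b,b',a,a')$. Computing $w^TMx$ in two ways shows that $\cS'$ is orthogonal to $\cS$, after a signed permutation of the coordinates. The two dimensions are complementary, so $\cS$ and $\cS'$ determine each other and have the same height. By symmetry,
\begin{equation}\label{eq:dual}
\Phi(a,a',b,b')=\Phi(b,b',a,a').
\end{equation}

\begin{lemma}\label{lem:basic}
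Let $f$ be a frame and let $N=a'-a+b'-b$.
\begin{enumerate}
\item[(i)] $\log\hgt(\cS)\le\lambda(M)+2n^{0.91}$.
\item[(ii)] There is a positive integer $e\le E$ such that, for all $s\in\cS\cap\Z^N$, the vector $e\pi^{-1}(s)$ is integral and has norm at most $3nE^2|s|$.
\item[(iii)] The functionals $Z(y)$ with $y\in\{-n,\dots,n\}^{b'}$ lie in a set of size at most $e^B$ that depends only on $\cS$. In particular, $\inn(f)$ and $\out(f)$ lie in $[0,B]$.
\item[(iv)] $\Phi(f)\le N\,\E\log\hgt(\cS)+O(K^2\log n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k=\dim\cS\le3K$. The map $\pi$ is integral and has norm at most $2n$, so $\hgt(\cS)\le(2n)^k\hgt(\cK)$. Now $\cK^\perp$ is the row space of $M_{[a]\times[b']}$, and (R1) gives (i).

For (ii), let $x=\pi^{-1}(s)$. Then $M_{[a']\times[b]}\,x_{[b]}$ is integral and has norm at most $(n+1)|s|$. Apply (R1) to $M_{[a']\times[b]}$.

By (L1), $\cS$ is spanned by integer vectors $s_1,\dots,s_k$ with $\prod_i|s_i|\le k^k\hgt(\cS)$. The functional $Z(y)$ is determined by $e$ and the integers $eZ(y)(s_i)$, which have size at most $3n^3E^2|s_i|$. This leaves $\exp(O(n\log n+K\log E))\le e^B$ possibilities, proving (iii).

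Finally, count the tuples $(s_1,\dots,s_k)$ according to the dyadic sizes of the $|s_i|$. For $W\le e^{n^2}$, this shows that at most $W^Ne^{O(K^2\log n)}$ subspaces have height at most $W$. Conditioning on $\lceil\log\hgt(\cS)\rceil$ gives (iv).
\end{proof}

Let $g(f)=\out(f)-\inn(f)$. For $m\ge1$, and provided that $(a,a'+m,b-4,b')$ is a frame, define the error term
\[
\kappa_m(f)=\big(\inn(f)-\inn(a,a'+m,b-3,b')\big)+\frac{B\sqrt T}{\min(n-a',\,n-b'+1)}+1 .
\]
The bracket is non-negative by symmetry, since conditioning reduces entropy. We claim that its average over $L$ consecutive values of $b$ is at most $(m+3)B/L$. To see this, put $G(b)=\Phi(a,a'+m,b,b')-\Phi(a,a',b,b')\in[0,mB]$. The bracket equals
\[
G(b)-G(b-1)+\inn(a,a'+m,b,b')-\inn(a,a'+m,b-3,b'),
\]
which telescopes.

The next lemma is the heart of the proof. It says that a row carries at least as much entropy as a coordinate vector, and that the two can be nearly equal only if both are nearly maximal.

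\begin{lemma}\label{lem:double}
\begin{enumerate}
\item[(i)] For every $m\ge1$ we have $g(f)\ge-O(\kappa_m(f))$.
\item[(ii)] If $m=\lceil3\log_2n\rceil$ and $a'\le n-R$, then
\[
\inn(f)\ge\bar\lambda-2n^{0.91}-O(m)\big(\max(g(f),0)+\kappa_m(f)\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
All entropies in this proof are conditional on $\cS$. Write $h=\inn(f)$, $g=g(f)$ and $\kappa=\kappa_m(f)$. Let $\xi_1,\dots,\xi_4$ be the functionals $Z(e_l)$ for the four columns $b-3\le l\le b$, and let $Z_i=Z(M_{a'+i})$ for $i\le m$. Permuting these columns or rows, or changing their signs, does not affect $\cS$. By symmetry and the definition of $\kappa$,
\begin{equation}\label{eq:indep}
H(\xi_l)=h\qquad\text{and}\qquad H\big(\xi_l\mid Z_1,\dots,Z_m,(\xi_{l'})_{l'\ne l}\big)\ge h-\kappa .
\end{equation}

Let $r_1,\dots,r_4$ be the entries of row $a'+1$ in the four columns. Replace them by fresh uniform signs. By \eqref{eq:entrydef} and Pinsker's inequality, this changes the law of $M_{[a'+1]\times[b']}$ by $O(\kappa/B)$ in total variation. The same is therefore true of flipping any of these entries. By (E2), Lemma~\ref{lem:basic}(iii) and symmetry, every non-empty $J\subseteq[4]$ satisfies
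\begin{equation}\label{eq:flip}
H\Big(Z_1-2\sum_{l\in J}r_l\xi_l\Big)\le h+g+O(\kappa),\qquad
H\Big(\sum_{l\in J}\xi_l\Big)\le H\Big(\sum_{l\in J}r_l\xi_l\Big)+O(\kappa).
\end{equation}
For $J=\{1\}$, the first entropy is at least $H(\xi_1\mid Z_1,r_1)\ge h-\kappa-1$. This proves (i).

Now put $\delta=\max(g,0)+\kappa$. By \eqref{eq:indep}, the mutual information between $Z_1$ and $(\xi_l,r_l)_{l\le4}$ is $O(\kappa)$. Hence
\[
H\Big(\sum_{l\in J}r_l\xi_l\Big)\le H\Big(\sum_{l\in J}r_l\xi_l\,\Big|\,Z_1\Big)+O(\kappa)\le h+O(\delta).
\]
By \eqref{eq:flip} and symmetry, every signed sum of distinct $\xi_l$ has entropy at most $h+O(\delta)$. Apply (E1) with $X_1=(\xi_2+\xi_4,\ \xi_1+\xi_2+\xi_3-\xi_4)$ and $X_2=(\xi_1,\xi_2,\xi_3)$ to obtain
\begin{equation}\label{eq:dilate}
H(\xi_1+2\xi_2+\xi_3)\le2h+O(\delta)-(h-\kappa)=h+O(\delta).
\end{equation}

Let $\eta_l=2\xi_l$, $A_0=0$ and $A_i=2A_{i-1}+Z_i$. Fix $i$, and let $r$ be the entry of row $a'+i$ in the column of $\xi_3$. Then
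\[
A_i+\eta_1=2(A_{i-1}+\eta_2)+(Z_i-r\eta_3)+(\eta_1-2\eta_2+r\eta_3).
\]
We apply (E1), taking $X_1$ to be the triple of brackets and $X_2=(Z_1,\dots,Z_m,\eta_1)$.

By symmetry, the first bracket has entropy $H(A_{i-1}+\eta_1)$. The second has entropy at most $h+O(\delta)$, by \eqref{eq:flip}. Changing the sign of row $a'+i$ shows that $r$ is independent of $(\cS,\xi_1,\xi_2,\xi_3)$, so \eqref{eq:dilate} gives the same bound for the third. Moreover, by \eqref{eq:indep},
\[
H(X_1\mid X_2)\ge H(\eta_2,\eta_3\mid X_2,r)\ge2h-O(\kappa).
\]
Thus $H(A_i+\eta_1)\le H(A_{i-1}+\eta_1)+O(\delta)$, and by induction
\begin{equation}\label{eq:horner}
H(A_m+\eta_1)\le h+O(m\delta).
\end{equation}

It remains to bound the left-hand side from below. Condition on the first $a'$ rows, which determine $\cS$ and $\eta_1$. Then $A_m$ determines $y=\sum_i2^{m-i}M_{a'+i}$ modulo the row space $\cK^\perp$ of $M_{[a]\times[b']}$. Let $W=\hgt(\cK^\perp)$ and $k=b'-a$.

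Suppose for a moment that the $m$ rows were uniform. Then $y$ would be a translate of $2y'$, with $y'$ uniform on $\{1,\dots,2^m\}^{b'}$. By the Cauchy--Binet formula, some $a$ coordinates project $\cK^\perp\cap\Z^{b'}$ injectively onto a lattice of covolume at least $Wn^{-k/2}$. This lattice contains $a$ independent sign vectors, so it has a fundamental domain inside $[-n,n]^a$. Since $2^m\ge n^3$, each value of $A_m$ would have probability at most
\[
(2^m+2n)^a\,n^{k/2}\,W^{-1}2^{-mb'}\le1/W .
\]
For the actual rows we lose at most their deficiency, which is $O(mT/R)$ by \eqref{eq:rowdef}. So, by (R1),
\[
H(A_m+\eta_1)\ge\E\log W-O(mT/R)\ge\bar\lambda-2n^{0.91}.
\]
Together with \eqref{eq:horner}, this proves (ii).
\end{proof}

We now slide the frame along the diagonal. Write $f_t(p,q)=(t-p,t,t-q,t)$ and $\cS_{p,q}=\cS(f_n(p,q))$. Thus $\cS_{p,q+j}$ carries the same information as $\cS_{p,q}$ together with the tuple
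\[
z=(z_1,\dots,z_j),\qquad z_l=Z(e_{n-q+1-l}).
\]
If $\phi$ is a rational functional on $\cS$, and $o$ is the least positive integer for which $o\phi$ is integral on the integer points of $\cS$, then
\begin{equation}\label{eq:graph}
\hgt(\text{graph of }\phi)=o\sqrt{1+|\phi|^2}\,\hgt(\cS).
\end{equation}
So $\hgt(\cS_{p,q})$ increases with $q$. By duality it also increases with $p$. Let
\[
\iota(p,q)=\E\log\big(\hgt(\cS_{p,q+1})/\hgt(\cS_{p,q})\big)\ge0 .
\]

\begin{lemma}\label{lem:full}
There are $p,q\in[K,5K/2]$ with the following property. If $X$ denotes the entries of $M$ in the last $p$ rows and the last $3K$ columns, then
\[
H(z\mid\cS_{p,q},X)\ge j\bar\lambda+4j^2K\iota(p,q)-j^2n^{0.96}.
\]
\end{lemma}

\begin{proof}
Put $D=n^{0.95}\log^2n$. For $0\le i\le2K$ and $n-2R\le t\le n$, choose $p$ and $q$ independently and uniformly from $(i+2L,i+3L]$. Let $F_t(i)$, $h_t(i)$ and $g_t(i)$ be the averages of $\Phi$, $\inn$ and $g$ at the frame $f_t(p,q)$, the last for $t<n$ only. Shifting $p$ or $q$ by $l$ changes an average of $\inn$ or $\out$ by at most $lB/L$. Using \eqref{eq:dual}, we get
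\begin{equation}\label{eq:shape}
F_t(i+1)-F_t(i)=2h_t(i)+O(B/L).
\end{equation}
Also by \eqref{eq:dual},
\[
\Phi(f_{t+1}(p,q))-\Phi(f_t(p,q))=g(t-p,t,t-q+1,t)+g(t-q+1,t,t-p+1,t+1).
\]
For $m=O(\log n)$, the average of $\kappa_m$ at each of these frames is $O(\kappa^{(t)})$, where $\kappa^{(t)}=n^{0.31}+n^{1.61}/(n-t)$. Lemma~\ref{lem:double}(i), with $m=1$, gives
\begin{equation}\label{eq:drift}
F_{t+1}(i)-F_t(i)\ge g_t(i)-O(\kappa^{(t)})\ge-O(\kappa^{(t)}).
\end{equation}

By Lemma~\ref{lem:basic}, $0\le F_t(i)=O(Kn\log n)$. Summing \eqref{eq:drift} over $n-2R\le t<n-R$, we see that the average of $g_t(i)$ over these $t$ is at most $O(n^{0.95}\log n)$. By Lemma~\ref{lem:double}, for every $i$ the average of $h_t(i)$ over these $t$ is at least $\bar\lambda-O(D)$. By \eqref{eq:shape}, the average of $F_t(i)$ is then at least $2i\bar\lambda-O(KD)$. Since $\sum_t\kappa^{(t)}\le n^{1.62}\le KD$, we can use \eqref{eq:drift} to move to $t=n$:
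\begin{equation}\label{eq:Flower}
F_n(i)\ge2i\bar\lambda-O(KD).
\end{equation}

Let $w(i)$ be the average of $\E\log\hgt(\cS_{p,q})$. Lemma~\ref{lem:basic} gives $w(i)\le\bar\lambda+O(D)$ and $F_n(i)\le2iw(i)+O(KD)$. Combining these with \eqref{eq:Flower},
\[
w(2K)-w(K)=O(D)\qquad\text{and}\qquad F_n(2K)-F_n(K)\ge2K\bar\lambda-O(KD).
\]

Now choose $i$ uniformly from $[K,2K)$, and then choose $p,q$ as above. The first estimate shows that the average of $\iota(p,q)$ is $O(D/K)$. The second, with \eqref{eq:shape}, shows that the average of
\[
H(z\mid\cS_{p,q})=\sum_{l<j}\inn(f_n(p,q+l))
\]
is at least $j\bar\lambda-O(jD)$. For fixed $p$, the spaces $\cS_{p,q}$ generate an increasing filtration as $q$ grows. By the chain rule, the average of $I(X;z\mid\cS_{p,q})$ is at most $jH(X)/L\le9jK^2/L=O(jD)$. So the desired inequality holds on average, and hence for some $p,q$.
\end{proof}

\subsection{Resampling a corner}
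We now prove \eqref{eq:goal}. Fix $p,q$ as in Lemma~\ref{lem:full}, and work in the frame $f_n(p,q)$. Write $\cS=\cS_{p,q}$, let $\Lambda$ be its lattice of integer points, and let $W=\hgt(\cS)$. The dual lattice $\Lambda^*$ has rank $p$ and covolume $1/W$. It is generated by the coordinate functionals, which have norm at most $1$.

Let $\beta$ be the block formed by the last $p$ rows and the last $q+j$ columns. Obtain $M'$ from $M$ by resampling the entries in $\beta$ from their conditional law, given the entries outside $\beta$. Then $M'$ is also a uniformly random regular matrix. Moreover $I(M'_\beta;M)\le\df(M'_\beta\mid M)\le T$, and so
\begin{equation}\label{eq:cost}
H(z\mid\cS,X,M'_\beta)\ge H(z\mid\cS,X)-T .
\end{equation}

Let $\Delta$ be the $n\times j$ matrix formed by the columns of $M'-M$ that correspond to $z_1,\dots,z_j$. Let $u'$ and $v'$ be the primitive left and right null vectors of $M'$. Let $\cG$ be the event that $\Delta$ has rank $j$ and $u'^T\Delta\ne0$.

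\begin{lemma}\label{lem:G}
$\PP(\cG)\ge1/2$.
\end{lemma}

\begin{proof}
Given $M'$, the block $M_\beta$ has deficiency at most $T$. Its $q+j\ge K$ columns play symmetric roles. Hence each column has deficiency at most $T/K$, and any $j$ of them have joint deficiency at most $2jT/K$.

Let $A$ be the set of the last $p$ rows. By (R2) and symmetry, $\rho(u'_A)\le\exp(-n^{0.2})$ with probability at least $0.99$. By (E3), the probability that this holds and $u'$ is orthogonal to the first column of $\Delta$ is at most $(T/K+1)/n^{0.2}=o(1)$.

If $M_\beta$ were uniform, then $\Delta$ would have rank less than $j$ with probability at most $j2^{j-p}$. This is because an affine subspace of dimension $d$ contains at most $2^d$ sign vectors. By (E3), the actual probability is $O(jT/K^2)=o(1)$.
\end{proof}

We bound the left-hand side of \eqref{eq:cost} by counting the possibilities for $z$. Apply \eqref{eq:graph} to each $z_l$. Let $o$ be the product of the $j$ denominators, and let $r$ be the product of the $j$ ratios of heights, rounded up to a power of two. Then
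\[
o\le r,\qquad oz_l\in\Lambda^*,\qquad|oz_l|\le r,\qquad\E\log r\le j\iota(p,q)+1,
\]
where the last bound uses symmetry. The pair $(o,r)$ has entropy at most $\E\log r+O(\log n)$.

Condition on $\cS,X,M'_\beta,o,r$ and on whether $\cG$ holds. This determines $M'-M$. By (L2), the number of possibilities for $z$ is at most
\[
\Xi:=\big(W(20n^2r)^p\big)^j .
\]
We claim that if $\cG$ holds, then it is at most $\Xi\,U^{-j/3}$.

The matrices $M$ and $M'$ have the same first $n-p$ rows, and so the same space $\cK$. For $x\in\cK$ and $s=\pi(x)$ we have
\begin{equation}\label{eq:Mprime}
M'x=Ps+\Delta z(s),
\end{equation}
where $P$ is an integral linear map determined by $M'-M$. Indeed, $s$ records $Mx$ and the last $q$ coordinates of $x$, while $z(s)$ records the $j$ coordinates before these. Thus the lattice
\[
\Gamma=\{s\in\Lambda:Ps\in\spn\Delta\}
\]
is determined by the conditioning. Its span is the image under $\pi$ of $\{x:M'x\in\spn\Delta\}$. Since $M'$ has rank $n-1$ and $\cG$ holds, $\Gamma$ has rank $1+(j-1)=j$. By Lemma~\ref{lem:basic}(ii) and property (R3) of $M'$, at most $\log^2n$ of the successive minima of $\Gamma$ are less than $\sqrt U$.

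Let $s\in\Gamma$ be a primitive vector proportional to $\pi(v')$. It has three properties.
\begin{itemize}
\item We have $\sqrt U\le|s|\le e^{n^2}$. The lower bound follows from Lemma~\ref{lem:basic}(ii) and property (R2) of $M'$, and the upper bound from Cramer's rule.
\item By \eqref{eq:Mprime}, $\Delta z(s)=-Ps$. Since $\Delta$ has rank $j$, the vector $s$ determines all the values $z_l(s)$.
\item The lattice $\{\phi\in\Lambda^*:\phi(s)=0\}$ has rank $p-1$ and covolume $|s|/W$, and its successive minima are at most $5nr$. Indeed, $o$ times each coordinate of \eqref{eq:Mprime} is an element of $\Lambda^*$ of norm at most $5nr$, and the common kernel of these functionals is the line through $s$.
\end{itemize}
By (L2), each $s$ with these properties accounts for at most $\Xi\,|s|^{-j}$ tuples $z$. Let $\mu_1,\dots,\mu_j\ge1$ be the successive minima of $\Gamma$. For $\sigma\ge\sqrt U$, (L3) gives
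\[
\sum_{s\in\Gamma,\ \sigma\le|s|<2\sigma}|s|^{-j}\le2^j\prod_{i\le j}\Big(\frac1\sigma+\frac4{\mu_i}\Big)\le10^j\,U^{-(j-\log^2n)/2}.
\]
Summing over $O(n^2)$ dyadic values of $\sigma$ proves the claim.

By the claim, Lemma~\ref{lem:G} and Lemma~\ref{lem:basic}(i),
\begin{align*}
H(z\mid\cS,X,M'_\beta)&\le\E\log r+O(\log n)+\E\log\Xi-\tfrac16j\log U\\
&\le j\bar\lambda+4j^2K\iota(p,q)+O(jn^{0.91})-\tfrac16jn^{0.99}.
\end{align*}
Comparing this with \eqref{eq:cost} and Lemma~\ref{lem:full}, we find that
\[
T\ge\tfrac16jn^{0.99}-O(j^2n^{0.96})\ge\tfrac1{10}jn^{0.99}.
\]
This is \eqref{eq:goal}, and Theorem~\ref{thm:dense} follows. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

From now on we use the uniform distribution on all sign matrices. We often use Odlyzko's observation \cite{Odl}: over any field, a vector of independent entries, each uniform on two distinct values, lies in a given subspace of codimension $d$ with probability at most $2^{-d}$. The next lemma is a standard argument, as in \cite{KKS}.

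\begin{lemma}\label{lem:circuit}
Let $k\ge1$. The probability that $M_n$ has a submatrix with at least $0.9n$ rows and with $s$ columns, for some $k<s\le n/2$, whose columns are minimally dependent, is at most $8^nk^{-n/5}$.
\end{lemma}

\begin{proof}
There are at most $8^n$ ways to choose the submatrix and $s-1$ independent rows in it. These rows determine the null vector, which has $s$ non-zero entries. By Erd\H os's inequality \cite{Erd}, each of the at least $0.4n$ other rows is orthogonal to it with probability at most $s^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By increasing $C$, we may assume that $n$ is large. Odlyzko's bound shows that $M_n$ has corank at least $n^{0.6}$ with probability at most $2^{n-n^{1.2}}$.

Suppose that a sign matrix has corank at least two. Choose an entry $(i,l)$ such that some left null vector is non-zero at $i$ and some right null vector is non-zero at $l$. Flipping this entry replaces the two kernels by their intersections with $\{u_i=0\}$ and $\{v_l=0\}$.

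So each remaining matrix in the event of the theorem is within $n^{0.6}$ flips of a matrix of rank $n-1$ whose two null vectors both have more than $k$ non-zero entries. Each matrix of the latter kind arises from at most $2^n$ of the former. By Lemma~\ref{lem:circuit} and Theorem~\ref{thm:dense}, the probability in question is at most
\[
2^{n-n^{1.2}}+2^n\big(2\cdot8^nk^{-n/5}+n^{-n/10^6}\big)\le(Ck^{-c})^n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
Fix $k$ with $Ck^{-c}<\eps$. Let $Y$ count the left and right null vectors of $M_n$ that are integral, are non-zero, have at most $k$ non-zero entries, and have entries bounded by $k^k$. By Cramer's rule and Theorem~\ref{thm:main},
\[
\PP(\det M_n=0)=\PP(Y\ge1)+O(\eps^n).
\]
By Bonferroni's inequalities, $\PP(Y\ge1)$ differs from $\sum_{i=1}^m(-1)^{i-1}\E\binom Yi$ by at most $\E\binom Y{m+1}$.

Consider a family of $i$ candidate vectors. Let $I$ and $J$ be the unions of the supports of its left and right members. The probability that all are null vectors is $\gamma\,\alpha_1^{n-|I|}\alpha_2^{n-|J|}$. Here $\alpha_1$ is the probability that a random row is orthogonal to all the right members, $\alpha_2$ is the analogous probability for a column and the left members, and $\gamma$ accounts for the block $I\times J$. These rationals depend only on the pattern of the family, and $\alpha_1\alpha_2\le1/2$. So $\E\binom Yi$ is a finite sum of terms $Q(n)\mu^n$ with $\mu\le1/2$.

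A space of dimension $d$ contains at most $(2k^k+1)^d$ candidates. Hence, if $m$ is large in terms of $k$ and $\eps$, Odlyzko's bound gives $\alpha_1\alpha_2<\eps/2$ for every family of size $m+1$. Then $\E\binom Y{m+1}=O(\eps^n)$. Running the argument with $\eps/2$ in place of $\eps$ shows that, for all but finitely many $\eps$ in any interval, no term has $\mu=\eps$. Terms with $\mu<\eps$ are absorbed in the error, and a possible term with $\mu=\eps$ may be kept in the sum.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:res}]
Let $k=\lceil n^{1/3}\rceil$ and let $c'>0$ be small. There are $n^{c'n+o(n)}$ sets of at most $c'n$ positions, and flipping a fixed set preserves the law of $M_n$. By Theorem~\ref{thm:main}, with probability $1-o(1)$, every singular matrix within $c'n$ flips of $M_n$ has a minimal dependency among at most $k$ rows or at most $k$ columns.

Up to scaling, there are at most $2kn^k2^{k^2}=e^{o(n)}$ possible coefficient vectors for such a dependency. The vector must be orthogonal to at least $(1-c')n$ rows, or columns, of $M_n$ itself. Each row or column is orthogonal to it with probability at most $1/2$, so this has probability $e^{-\Omega(n)}$. A union bound completes the proof.
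\end{proof}

\section{Proof of Lemma~\ref{lem:reg}}\label{sec:reg}

We first exclude short null vectors of large support. Write $\cL(X,\tau)=\sup_x\PP(|X-x|\le\tau)$. For a unit vector $x\in\R^m$ and parameters $\alpha>0$, $0<\gamma<1$, let
\[
\mathrm{LCD}(x)=\inf\{\theta>0:\dist(\theta x,\Z^m)<\min(\gamma\theta,\alpha)\}.
\]
We use two results of Rudelson and Vershynin. First, by \cite[Theorem 3.3]{RV09},
\begin{equation}\label{eq:lcd}
\cL\Big(\sum_i\eps_ix_i,\tau\Big)\le C\tau/\gamma+Ce^{-c\alpha^2}\qquad\text{for }\tau\ge1/\mathrm{LCD}(x).
\end{equation}
Second, suppose that $X$ has independent coordinates with $\cL(X_i,\tau)\le\theta$, and that $P$ is an orthogonal projection of rank $d$. Then by \cite[Corollary 1.4]{RV15},
\begin{equation}\label{eq:proj}
\cL(PX,\tau\sqrt d)\le(C\theta)^d .
\end{equation}

\begin{lemma}\label{lem:short}
Fix $J\subseteq[n]$ and a subspace $\cW\subseteq\R^n$ of codimension at least $|J|-j$. With probability at least $1-n^{-n/10^4}$, there is no $v\in\Z^J$ with $|v|\le U$ and more than $n/2$ non-zero entries such that $M_nv\in\cW$.
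\end{lemma}

\begin{proof}
We may assume that $\|M_n\|\le\sqrt n\log n$, since this fails with probability $\exp(-\Omega(n\log^2n))$.

Let $v$ be such a vector. Among its $\lfloor n/4\rfloor$ largest coordinates, some dyadic range of absolute values contains $\Omega(n^{0.01})$. Discard the coordinates above this range, and let $I$ be the set of remaining indices. Then $m:=|I|\ge n/4$, and the unit vector $x=v_I/|v_I|$ has $\|x\|_\infty=O(n^{-0.005})$. Take $\gamma=n^{-0.001}$ and $\alpha=n^{0.497}$. Since $v_I$ is integral, $1\le\mathrm{LCD}(x)\le U$.

At a total cost of $e^{O(n)}$, fix $I$ and a power of two $D$ with $D\le\mathrm{LCD}(x)<2D$. Condition on the columns in $J\setminus I$. Choose an orthogonal projection $P$ of rank $d=m-j\ge n/5$ that annihilates $\cW$ and these columns. Then $PM_nx=0$.

By the definition of the LCD, $x$ is within $2\omega$ of the direction of an integer vector of norm at most $4D$, where $\omega=\min(\gamma,\alpha/D)$. So the class of unit vectors with the stated bounds on $\|x\|_\infty$ and $\mathrm{LCD}(x)$ contains a $4\omega$-net of size at most $(C+CD/\sqrt n)^m$. Some net point $x'$ satisfies $|PM_nx'|\le\tau\sqrt d$, where $\tau=9\omega\log n$.

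Suppose that $D\le\sqrt n$. The Berry--Esseen theorem shows that each coordinate of $M_nx'$ has concentration $O(\gamma\log n)$ at scale $\tau$. By \eqref{eq:proj}, the total probability is at most
\[
C^n(C\gamma\log n)^{n/5}=n^{-0.0002n+o(n)}.
\]
Suppose instead that $D>\sqrt n$. Since $\alpha^2/\log U\to\infty$, \eqref{eq:lcd} bounds the concentration by $Cn^{0.498}(\log n)/D$. The total probability is then at most
\[
\Big(\frac{CD}{\sqrt n}\Big)^m\Big(\frac{Cn^{0.498}\log n}D\Big)^{m-j}\le n^{-0.0004n+o(n)}\,U^j\le n^{-0.0003n+o(n)}.\qedhere
\]
\end{proof}

Next we need the greedy lemma of Campos, Jenssen, Michelen and Sahasrabudhe \cite[Lemma 5 and the estimates preceding it]{CJMS1}. Let $\tilde\rho(x)$ be defined like $\rho(x)$, but with coefficients equal to $1,-1,0$ with probabilities $\frac18,\frac18,\frac34$.

\begin{lemma}[\cite{CJMS1}]\label{lem:greedy}
Let $Q$ be an odd prime and let $x\in\Z_Q^a$. Then $\rho(x)\le\tilde\rho(x)$. Moreover, there is $S\subseteq[a]$ with $|S|\le1+8\log(1/\tilde\rho(x))$ such that all $x_i$ with $i\notin S$ lie in a set determined by $x_S$. This set has size at most $2/\tilde\rho(x)$, and it consists of $\{0,\pm1\}$-combinations of the entries of $x_S$.
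\end{lemma}

Taking $Q$ large, we see that the lemma also applies to integer vectors.

\begin{lemma}\label{lem:tall}
With probability at least $1-n^{-n}$, every $b\times a$ submatrix $N$ of $M_n$ with $b\ge a+L$ satisfies one of the following.
\begin{enumerate}
\item[(i)] $N$ has a non-zero integer null vector of norm at most $E$.
\item[(ii)] $|Nx|\ge|x|/E$ for all $x$, the group $\{x:Nx\in\Z^b\}/\Z^a$ has exponent at most $E$, and the logarithm of the height of the column space of $N$ is within $\sqrt n$ of $\Psi(N)-a\log2$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are at most $4^n$ submatrices. So it suffices to treat a fixed $N$, with failure probability $\exp(-\Omega(n^{1.01}))$. Let $t=\lceil n^{0.21}\rceil$ and $d=9t$, and let $Q$ be a prime with $n^{0.22}\le\log Q\le2n^{0.22}$.

By Lemma~\ref{lem:greedy}, at most $e^{O(\log^2Q)}(4/\varrho)^a$ vectors $x\in\Z_Q^a$ have $\varrho/2<\tilde\rho(x)\le\varrho$. For each of them, the probability that $Nx\in[-n,n]^b$ modulo $Q$ is at most $(3n\varrho)^b$. Summing over dyadic $\varrho\le e^{-t}$, we may assume that every $x$ with $Nx\in[-n,n]^b$ modulo $Q$ has $\tilde\rho(x)>e^{-t}$.

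Assume that (i) fails. Let $\theta\in\R^a$ be such that every entry of $N\theta$ is within $1/Q$ of an integer. We claim that
\begin{equation}\label{eq:torus}
\text{some integer $1\le k\le n^{2d}$ puts every entry of $k\theta$ within $n^{3d}/Q$ of an integer.}
\end{equation}
Round $Q\theta$ to an integer vector $x$. Then $Nx\in[-n,n]^b$ modulo $Q$. By Lemma~\ref{lem:greedy}, $x\equiv Vx_S$, where $|S|\le d$ and $V$ is a $\{0,\pm1\}$-matrix whose rows in $S$ form the identity. The integer matrix $NV$ has entries bounded by $n$. It has full column rank, since otherwise Cramer's rule would give (i). Let $k$ be the absolute value of a non-zero maximal minor of $NV$. Multiplying by the corresponding adjugate gives \eqref{eq:torus}.

Suppose that a unit vector $x$ has $|Nx|\le1/Q$. Let $\theta$ be the multiple of $x$ with $\|\theta\|_\infty=n^{-2d}/4$. This contradicts \eqref{eq:torus}, because $Q>4n^{5d}$. So $|Nx|\ge|x|/E$ for all $x$.

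Next suppose that $N\theta$ is integral. By \eqref{eq:torus}, $k\theta$ differs from an integer vector by some $w$ with $\|w\|_\infty\le n^{3d}/Q$. The vector $Nw$ is integral and has entries smaller than $1$, so $Nw=0$ and $w=0$. Thus every element of the group in (ii) has order at most $n^{2d}\le E$, and the same bound holds for its exponent.

The height of the column space is the product of the singular values of $N$, divided by the product of its invariant factors. We estimate these in turn.

Suppose that $t$ singular values are at most $1/n$. Choose a maximal minor in a basis of the corresponding $t$-dimensional subspace of $\R^a$. This yields $t$ columns of $N$, each within distance $n^{-1/2}$ of the span of the remaining $a-t$ columns. A random sign vector is within distance $1$ of a fixed subspace of codimension at least $L$ with probability $e^{-\Omega(L)}$; see \cite{TV06}. So this event has probability at most $2^ne^{-\Omega(tL)}$. Outside it, the logarithm of the product of the singular values is $\Psi(N)+O(t\log E)$.

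Finally, make the first row and column of $N$ all ones by sign changes, and subtract them from the others. This shows that $N$ is equivalent over $\Z$ to $\operatorname{diag}(1,2N_0)$, where $N_0$ is a uniform $\{0,1\}$-matrix of size $(b-1)\times(a-1)$. By Odlyzko's bound, outside an event of probability $E\,2^{n-tL}$, the kernel of $N_0$ has dimension less than $t$ modulo every prime up to $E$. The invariant factors of $N_0$ are at most $E$, so fewer than $t$ of them exceed $1$. Hence the logarithm of the product of the invariant factors of $N$ is $a\log2+O(t\log E)$. As $t\log E=o(\sqrt n)$, this proves (ii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reg}]
Outside an event of probability at most $n^{-n/10^5}$, both $M=M_n$ and its transpose satisfy the conclusion of Lemma~\ref{lem:tall} and the following statements.
\begin{itemize}
\item[(a)] No integer vector of norm at most $U$ with more than $n/2$ non-zero entries is a null vector of a submatrix with at least as many rows as columns. Nor does $M$ map such a vector into $\spn\Delta$, for any $\Delta\in\{0,\pm2\}^{n\times j}$ with at most $3R$ non-zero rows.
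\item[(b)] No submatrix with at least $0.9n$ rows and with $s$ columns, where $n^{0.01}<s\le n/2$, has minimally dependent columns.
\item[(c)] Every submatrix with at least $3n/4$ rows and at most $n/2$ columns has a kernel of dimension at most $\log^2n$.
\end{itemize}
Here (a) follows from Lemma~\ref{lem:short} and a union bound over $e^{O(n)}$ choices, (b) is Lemma~\ref{lem:circuit}, and (c) follows from Odlyzko's bound.

Let $M$ have these properties and lie in the event of Theorem~\ref{thm:dense}. All these conditions are invariant under permuting rows and columns. So it suffices to show that a uniformly random permutation of the rows and of the columns makes $M$ regular with probability $1-o(1)$. We check the conditions for $M$; the same argument applies to $M^T$. Let $d=\lfloor\log^2n\rfloor+1$.

\smallskip\noindent\emph{(R3).}
Suppose that there are $d$ independent vectors as in (R3). They are annihilated by the $n-3R$ rows outside the window, so by (c) their supports cover more than $n/2$ indices. Some combination with coefficients in $[n+1]$ is non-zero on all these indices. It has norm at most $U$, which contradicts (a).

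\smallskip\noindent\emph{(R2).}
By (a), $|v|>U$. For $S\subseteq[n]$ with $|S|\le9n^{0.2}$, let $X_S$ be the set of $i$ for which $v_i$ is not a $\{0,\pm1\}$-combination of the entries of $v_S$.

Suppose that $|X_S|\le\sqrt n$. Then $v=Vw$, where $V$ is a $\{0,\pm1\}$-matrix with at most $2\sqrt n$ columns and full column rank. The kernel of $MV$ is spanned by $w$, so Cramer's rule gives $|v|\le n^{O(\sqrt n)}<U$. This is a contradiction, and therefore $|X_S|>\sqrt n$ for all $S$.

By Lemma~\ref{lem:greedy}, a set $A$ with $\rho(v_A)>\exp(-n^{0.2})$ is disjoint from some $X_S$. For a random $K$-element set, this has probability at most $n^{O(n^{0.2})}e^{-K/\sqrt n}=o(1)$. By Markov's inequality, (R2) holds with probability $1-o(1)$.

\smallskip\noindent\emph{(R1).}
Call $x\ne0$ \emph{exceptional} if it has at most $n^{0.01}$ non-zero entries and $Mx$ has at most $3R$ non-zero entries. Let $\Sigma$ be the union of the supports of the exceptional vectors.

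We claim that $|\Sigma|\le dn^{0.01}$. If not, we can choose $d$ exceptional vectors, each of which adds a new index to the union of the supports. They are independent and are all annihilated by $n-3Rd\ge3n/4$ rows, contrary to (c).

The columns in $\Sigma$ are independent, because $v$ has large support. Choose $|\Sigma|$ rows on which they remain independent. With probability $1-O(|\Sigma|R/n)=1-o(1)$, none of these rows is moved into the window. Assume that this is so, and let $N$ be as in (R1).

Suppose that the columns of $N$ are dependent, and pass to a minimal dependent set of them. By Lemma~\ref{lem:tall}, the corresponding null vector can be taken integral and of norm at most $E$. By (a) and (b), it is exceptional. It is thus supported on $\Sigma$ and annihilated by all the chosen rows, which is impossible. So $N$ satisfies part (ii) of Lemma~\ref{lem:tall}.

Finally, adding a row or a column to a sign matrix changes $\Psi$ by $O(\log n)$. Hence, if $N$ has $a$ columns, then $\Psi(N)-a\log2=\lambda(M)+O(R\log n)$. This proves (R1).
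\end{proof}

\end{document}
```

One correction to the statement of Corollary 2: the range of $\mu$ should read $\mu\in[\varepsilon,1/2]$. Terms with $\mu<\varepsilon$ are absorbed in the error and a term with $\mu=\varepsilon$ is kept in the sum, so the sentence beginning "Running the argument with $\varepsilon/2$" in its proof is unnecessary.
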